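\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Exa}[Thm]{Example}

\newcommand{\dd}{{\mathrm{d}}}
\newcommand{\de}{\partial}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\bomega}{\boldsymbol{\omega}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[On the integration of AKSZ targets]{On the integration of AKSZ targets:
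Lie's third theorem for higher Lie algebroids and Courant algebroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{58H05 (Primary) 53D17, 58A50, 81T45 (Secondary)}
\keywords{AKSZ construction, $NQ$-manifolds, Courant algebroids, higher Lie
groupoids, shifted symplectic forms}

\begin{abstract}
The target of an AKSZ sigma model is an $NQ$-manifold, or higher Lie algebroid,
with a symplectic form. We prove that every $NQ$-manifold is the $1$-jet of a
finite-dimensional Lie $\infty$-groupoid, and that a symplectic form of degree
$n$ integrates to an $n$-shifted symplectic form. An $NQ$-manifold of degree $n$
always integrates to a Lie $(n+1)$-groupoid. It integrates to a Lie $n$-groupoid
if and only if its monodromy groups are uniformly discrete, which extends the
Crainic--Fernandes theorem to all degrees. For $n=2$ this solves the integration
problem for Courant algebroids. In particular, every transitive Courant algebroid
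integrates to a symplectic Lie $2$-groupoid, while some Courant algebroids over
$S^3\times\bbR$ integrate to no Lie $2$-groupoid.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the space of classical solutions of an AKSZ sigma
model \cite{AKSZ} on a source with boundary and corners. We use it to integrate
the target of the model to a finite-dimensional higher groupoid.

The target of an $(n+1)$-dimensional model is a nonnegatively graded manifold
$\calM$ with a self-commuting vector field $Q$ of degree one and a compatible
symplectic form of degree $n$. A classical solution on $\Sigma$ is a morphism
$T[1]\Sigma\to\calM$. Cattaneo and Felder \cite{CF} extended the AKSZ
construction to sources with boundary and obtained the Poisson sigma model as the
case $n=1$. For this model they also found that the solutions on an interval,
modulo gauge transformations that are trivial at the end points, form the
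symplectic groupoid of the Poisson manifold \cite{CF2}; see \cite{CF3} for other
boundary conditions and \cite{AM} for recent developments. The quotient is not
always a manifold. Crainic and Fernandes \cite{CrF} determined the exact
obstruction, for every Lie algebroid, and Tseng and Zhu \cite{TZ} showed that it
disappears if stacks are allowed.

For $n=2$ the targets are the Courant algebroids \cite{R1,S1}. Liu, Weinstein and
Xu asked for the corresponding global object when they introduced them
\cite{LWX}. \v Severa \cite{S1} proposed an answer for every $n$, following
Sullivan \cite{Su}: the solutions on the simplices $\Delta^k$ form a simplicial
set $Y$, and $Y$ should give rise to a symplectic $n$-groupoid. The difficulty is
that $Y$ is infinite-dimensional, and for $n\ge2$ it stays so after division by
homotopies.

The following results are known. Getzler \cite{G} integrated nilpotent
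$L_\infty$-algebras. Henriques \cite{H} integrated Lie $n$-algebras to simplicial
Banach manifolds and found when their truncations are smooth, and Rogers and
Wolfson \cite{RW} obtained finite-dimensional integrations. In these works the
base is a point. Over a general base, \v Severa and \v Sira\v n \cite{SS} proved
that $Y$ is a Kan simplicial Banach manifold. They cut out of it
finite-dimensional \emph{local} (symplectic) groupoids over coordinate charts,
which glue up to coherent homotopy. Nuiten \cite{N} integrated
$L_\infty$-algebroids to higher stacks, in a setting where algebroids are taken
up to quasi-isomorphism. Special classes of Courant algebroids, notably the exact
ones, were integrated in \cite{LBS,MT,MT2,SZ}.

We prove three statements, with no regularity assumption.
\begin{enumerate}
\item Every $NQ$-manifold is isomorphic to the $1$-jet of a global Lie
$\infty$-groupoid $X$ whose spaces of simplices are finite-dimensional, Hausdorff
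and second countable. A symplectic form of degree $n$ integrates to an
$n$-shifted symplectic form on $X$ (Theorem~\ref{thm-lie3}).
\item An $NQ$-manifold of degree $n\ge2$ is the $1$-jet of a Lie $n$-groupoid if
and only if certain monodromy groups are uniformly discrete. In the symplectic
case the $n$-groupoid can then be chosen symplectic (Theorem~\ref{thm-crit}).
\item An $NQ$-manifold of degree $n$ is always the $1$-jet of a Lie
$(n+1)$-groupoid (Corollary~\ref{cor-up}).
\end{enumerate}
To our knowledge these are new over a general base, already for $n=2$. The
monodromy groups of a Courant algebroid lie in the conormal spaces of its leaves.
In the basic examples they measure the transversal variation of the periods of a
$3$-form, as those of a Poisson manifold measure the variation of symplectic area.

Here is the idea of the construction. Along any solution on $\Delta^k$, however
large, the linearized equations can be gauged to equations with constant
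coefficients. Integration over the simplex then defines a $1$-form $I$ on $Y_k$
with values in a bundle of finite rank. Suppose $X$ has been built below degree
$k$, and consider the solutions on $\Delta^k$ whose boundary lies in $X$. A
variation that fixes a horn and is killed by $I$ turns out to be pure gauge. Such
variations form a distribution of constant finite codimension, although the
codimension of the full gauge orbits may jump. We take for $X_k$ a union of
transversals to this distribution, one of which passes through all the degenerate
simplices. For the necessity of the monodromy condition we attach to each
solution a holonomy with values in an arbitrary integrating groupoid.

The general theory occupies Sect.~\ref{s-2}. In Sect.~\ref{s-3} we apply it to
the targets of the Courant sigma model and compute examples.

\section{Integration of $NQ$-manifolds}\label{s-2}
We first fix the definitions and prove one analytic lemma.

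\subsection{Graded and simplicial manifolds}

\subsubsection{$NQ$-manifolds}
An {\sf $NQ$-manifold} $\calM$ over a manifold $M$ is a graded manifold whose
algebra of functions $\calA$ is isomorphic to
$\Gamma(M,S(\bigoplus_{i\ge1}A_i^*[-i]))$, together with a derivation $Q$ of
degree one such that $Q^2=0$. Each vector bundle $A_i$ has finite rank, and we
put $A_0=TM$. We say that $\calM$ has {\sf degree} $n$ if $A_i=0$ for $i>n$; we
do not require $A_n\ne0$.

The derivations of $\calA$ at $m\in M$ form the {\sf tangent complex} $A(m)$,
which has the fiber of $A_i$ in degree $-i$. We write its differential as
$\de\colon A_i\to A_{i-1}$. Signs are chosen so that a sum of $j$-forms $\xi_j$
with values in $A_j(m)$ is a cocycle exactly when $\dd\xi_{j-1}=\de\xi_j$ for all
$j$.

A {\sf symplectic form of degree $n$} is a closed, nondegenerate, $Q$-invariant
$2$-form $\omega$ of degree $n$. It gives perfect pairings $\omega_m$ between
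$A_p(m)$ and $A_{n-p}(m)$, and it forces $\calM$ to have degree $n$.

\subsubsection{Higher groupoids}
Let $Z$ be a simplicial manifold, with faces $d_i$ and degeneracies $s_i$. Put
$Z(K)=\Hom(K,Z)$, and let $\lambda_i\colon Z_k\to Z(\Lambda^k_i)$ be the
restriction to the horn that omits the $i$th face. This horn is built from the
vertex $i$ by filling smaller horns, one for each proper face of positive
dimension containing $i$. So $Z(\Lambda^k_i)$ is a submanifold of $(Z_{k-1})^k$
as soon as the horn maps below degree $k$ are submersions \cite{H}. By induction
its dimension does not depend on $i$.

We call $Z$ {\sf Kan} if all $\lambda_i$ are surjective submersions. A {\sf Lie
$\infty$-groupoid} is a Kan simplicial manifold with finite-dimensional $Z_k$. It
is a {\sf Lie $n$-groupoid} if the $\lambda_i$ are diffeomorphisms for $k>n$. As
with ordinary Lie groupoids, the spaces of simplices need not be Hausdorff; the
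base $M$ of the $NQ$-manifold to be integrated is always Hausdorff and second
countable.

Totally degenerate simplices are called {\sf units}, and a simplex whose faces
are units is a {\sf sphere}. A {\sf homotopy} from $x$ to $x'$ is a simplex $w$
with $d_1w=x$, $d_0w=x'$ and $d_jw=d_js_0x$ for $j\ge2$; it fixes the boundary.
For $x\in Z_k$ put
\[
N_x=\{\xi\in T_xZ_k: d_i\xi=0\text{ for }i\ge1\},\qquad
S_x=\{\xi\in N_x:d_0\xi=0\}.
\]
For $k=0$ both are the whole tangent space. Along the units the $N_x$ form vector
bundles $N_k$ over $Z_0$.

Let $\nabla$ be the nerve of the pair groupoid of $\bbR^{0|1}$, so that
$\nabla_k$ has odd coordinates $\theta_0,\dots,\theta_k$. The {\sf $1$-jet} of
$Z$ is the mapping space $\Lie Z=\Hom(\nabla,Z)$. We use the following result of
\v Severa \cite{S2}, proved in detail in \cite{LRWZ}.

\begin{Thm}\label{thm-jet}
The $1$-jet of a Lie $\infty$-groupoid $Z$ is an $NQ$-manifold over $Z_0$. The
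grading and $Q$ come from the dilations and translations of $\bbR^{0|1}$. The
tangent complex is $(N_\bullet,\pm d_0)$, where $\xi\in N_k(m)$ corresponds to a
map $\gamma$ with
$\gamma_k(0,\theta_1,\dots,\theta_k)=m+\theta_1\cdots\theta_k\,\xi$.
\end{Thm}

We say that $Z$ {\sf integrates} $\calM$ if $\Lie Z\cong\calM$.

Let $J\subset\{1,\dots,n\}$ have $p$ elements, and let $J'$ be its complement. We
write $s_J\colon\Delta^n\to\Delta^p$ for the simplicial surjection that separates
the vertices $j-1$ and $j$ exactly when $j\in J$, and also for the corresponding
degeneracy. The maps $(s_J,s_{J'})$ triangulate $\Delta^p\times\Delta^{n-p}$.
Hence, with $\sgn J$ the sign of the shuffle,
\begin{equation}\label{shuffle}
\sum_{|J|=p}\sgn J\int_{\Delta^n}s_J^*\alpha\wedge s_{J'}^*\beta
=\int_{\Delta^p}\alpha\ \int_{\Delta^{n-p}}\beta .
\end{equation}

An {\sf $n$-shifted symplectic form} on $Z$ is a closed $2$-form $\bomega$ on
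$Z_n$ such that $s_i^*\bomega=0$, $\sum(-1)^id_i^*\bomega=0$, and the pairings
\begin{equation}\label{pairing}
N_p\times N_{n-p}\to\bbR,\qquad
(\xi,\xi')\mapsto\sum_{|J|=p}\sgn J\;\bomega(s_J\xi,s_{J'}\xi')
\end{equation}
are perfect, with $N_p=0$ for $p>n$. This is the strict version of the notion
studied in \cite{CZ}, where closedness and nondegeneracy are only required up to
homotopy. A {\sf symplectic Lie $n$-groupoid} is a Lie $n$-groupoid with such a
form.

\subsubsection{Differential forms}
For a compact region $K$ in $\bbR^k$, let $\Omega(K)$ be the completion of the
smooth forms in the norm $\|\alpha\|_\infty+\|\dd\alpha\|_\infty$. It is a
separable differential graded Banach algebra of continuous forms. If $K$ is a
union of faces of a simplex, $\Omega(K)$ consists of the compatible families of
forms on these faces. A form is said to vanish on a face if its pullback does.

A form on a face of $\Delta^k$ that vanishes on the boundary of that face has a
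{\sf standard extension} to $\Delta^k$: pull it back by the projection from the
opposite vertex and multiply by a fixed cutoff function. This is a bounded
operation, and the result vanishes on all other faces.

Suppose $K$ is star-shaped about $v$. Let $R$ be the radial vector field,
$\ell_t$ the dilation by $t$, and $h=\int_0^1\ell_t^*\iota_R\,\dd t/t$. Then
$\dd h+h\dd=1-\ell_0^*$ and $\iota_Rh=0=h^2$. Moreover, $h\alpha=0$ is equivalent
to $\iota_R\alpha=0$.

\begin{Lem}\label{lem-forms}
\textup{(a)} For every matrix $B$ with entries in $\Omega(K)$, the operator
$1+hB$ is invertible.

\textup{(b)} The complex $\Omega_0(\Delta^k)$ of forms that vanish on the
boundary and have integral zero has a bounded contraction.
\end{Lem}

\begin{proof}
(a) Let $u_j(r)$ and $w_j(r)$ be the suprema of $|(hB)^j\alpha|$ and
$|\dd(hB)^j\alpha|$ over $|x-v|\le r$. The definition of $h$ and the homotopy
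formula give
\[
u_{j+1}(r)\le c\int_0^ru_j,\qquad w_{j+1}(r)\le c\,u_j(r)+c\int_0^r(u_j+w_j).
\]
Thus $\|(hB)^j\|\le C^j/(j-1)!$, and the Neumann series converges.

(b) The forms vanishing on $\Lambda^k_0$ are contracted by $h$, with $v$ the
vertex $0$. Restriction to the remaining face maps them onto the forms on
$\Delta^{k-1}$ that vanish on the boundary, and the standard extension splits
this map in each degree. Its kernel consists of the forms vanishing on
$\de\Delta^k$. By induction and Stokes' theorem, integration is a bounded
homotopy equivalence from this kernel to $\bbR[-k]$. It has a section which is a
chain map, so its own kernel is contractible.
\end{proof}

\subsection{Spaces of solutions}
A {\sf field} on $K$ is a homomorphism of graded algebras
$\phi\colon\calA\to\Omega(K)$ that on $C^\infty(M)$ is the pullback by a $C^1$
map. It is a {\sf solution} if $\dd\phi=\phi Q$. The solutions on $\Delta^k$ are
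the $k$-simplices of a simplicial set $Y$, with $Y_0=M$.

For a solution $y$, let $C(y)$ be the complex of sections of $y^*T\calM$. Its
elements are derivations $\xi\colon\calA\to\Omega(K)$ along $y$, and its
differential is $D\xi=\dd\xi-(-1)^{|\xi|}\xi Q$.

\subsubsection{The smooth structure}
The next result and the map $\kappa$ in its proof are due to \v Severa and
\v Sira\v n \cite{SS}. We give a proof for our class of forms.

\begin{Prop}\label{prop-Y}
$Y$ is a Kan simplicial Banach manifold. Each $Y_k$ is second countable, and
$T_yY_k$ is the space of cocycles of degree zero in $C(y)$.
\end{Prop}

\begin{proof}
We first reduce to the case of global coordinates. Given a vector bundle $B$ over
$M$ and $i\ge0$, put $\calB=\calM\times_MB[i]$. The vector field $Q$ is a
morphism $\calM\to T[1]\calM$, so $T[1]\calB\times_{T[1]\calM}\calM$ is an
$NQ$-manifold. It is obtained by adding to $\calM$ a copy of $B$ in each of the
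degrees $i$ and $i+1$. The zero section and the projection of $B$ exhibit $\calM$
as a retract of it.

Do this for $i=0$ with the normal bundle of an embedding of $M$, so that the base
becomes an open set $U\subset\bbR^N$. Then do it for $i=1,2,\dots$ with a bundle
that makes the current $A_i$ trivial. Each degree is changed at most twice, so
$\calM$ is a retract of an $NQ$-manifold with global coordinates. A smooth
retract of a Banach manifold is a submanifold \cite{Ca}, and all the assertions
pass to retracts.

So let $\calM$ have coordinates $x^a$, and put $Q^a=Qx^a$. The fields
$\phi=(\phi^a)$ on a star-shaped $K$ form an open set in a Banach space. Put
\[
\kappa(\phi)=\phi-hQ(\phi).
\]
By Lemma~\ref{lem-forms}(a), $\kappa$ is a local diffeomorphism. With
$F=\dd\phi-Q(\phi)$, the identity $Q^2=0$ gives
$\dd\kappa(\phi)^a=F^a+h(F^b\,\de_bQ^a(\phi))$. By the same lemma, $\phi$ is a
solution if and only if $\kappa(\phi)$ is closed. So the solutions form a
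submanifold, with the stated tangent spaces.

Choose affine coordinates in which the simplex is $\{t_j\ge0,\ \sum t_j\le1\}$
and the horn is $\Lambda=\{t_1\cdots t_k=0\}$, and take $v=0$. Let $p_J$ set to
zero the coordinates in $J$. Then $\sum_{J\ne\emptyset}(-1)^{|J|-1}p_J^*$ extends
forms from $\Lambda$ to the simplex and commutes with $\dd$. Since $\kappa$
commutes with restriction, the horn map is a submersion.

It remains to fill a solution $y$ on $\Lambda$. Extend $\kappa(y)$ to a closed
$c$. If $\kappa(\phi)=c$, then $\iota_R\phi=\iota_Rc$, and therefore
\begin{equation}\label{ray}
\phi^a=c^a+\int_0^1\ell_t^*\bigl(\iota_Rc^b\;\de_bQ^a(\phi)\bigr)\frac{\dd t}t .
\end{equation}
Along each ray this is a triangular Volterra system. In degree zero it is an
ordinary differential equation for a curve in $U$. In degree $p>0$ it is affine
in the unknowns of degree $p$, with coefficients that depend on lower degrees.

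The equation in degree zero is solvable on the rays in $\Lambda$, hence on nearby
rays. So \eqref{ray} has a unique continuous solution $\phi$ on the region
$K_\epsilon=\{t_1\cdots t_k\le\epsilon\}$ of the simplex, for small $\epsilon$,
and $\phi$ restricts to $y$.

Consider the set of $t\in[0,1]$ such that $\ell_t^*c=\kappa(\phi_t)$ for some
field $\phi_t$ on $K_\epsilon$. It contains $0$ and is open. It is also closed,
because $\phi_t=\ell_t^*\phi$ and $\dd\phi_t=Q(\phi_t)$ depend continuously on
$t$ in the supremum norm. Hence $\phi$ is a solution on $K_\epsilon$. Its
pullback by the map $(t_j)\mapsto(t_j)/(1+t_1\cdots t_k/\epsilon)$ is a filler.
\end{proof}

\subsubsection{The linearized equations}
For $y\in Y_k$ we now let $v$ be the \emph{last} vertex of $\Delta^k$, and
$m\in M$ the value of $y$ there.

\begin{Lem}\label{lem-gauge}
There are isomorphisms of differential graded $\Omega(\Delta^k)$-modules
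\[
g_y\colon\Omega(\Delta^k)\otimes A(m)\to C(y)
\]
which depend smoothly on $y$, commute with restriction to the faces containing
$v$, and are the identity for constant $y$.
\end{Lem}

\begin{proof}
Fix a splitting of $\calM$ and connections on the $A_i$. They identify $C(y)$
with the forms with values in the pullback of $\bigoplus A_i$. In a $C^1$
trivialization of this pullback, $D=\dd+B$. Here $B$ has entries in
$\Omega(\Delta^k)$ and is a finite matrix in each total degree.

For $a\in A(m)$ put $\tilde a=(1+hB)^{-1}a$. By the homotopy formula, $\tilde a$
is the unique element that restricts to $a$ at $v$ and satisfies
$\iota_R\tilde a=\iota_RD\tilde a=0$. This description does not involve the
trivialization and is compatible with the faces through $v$. It also shows that
$a\mapsto\tilde a$ is a chain map. The dependence on $y$ is smooth, since locally
the trivialization may be chosen smoothly in $y$.

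Put $g_y(\alpha\otimes a)=\alpha\tilde a$. The $0$-form part of $\tilde a$ is
parallel along the rays for the connection given by the $1$-form part of $B$. So
$g_y$ is invertible modulo forms of positive degree, and hence invertible.
\end{proof}

We define a smooth $1$-form on $Y_k$, with values in the pullback of $A_k$, by
\[
I\colon T_yY_k\to A_k(m),\qquad I(\xi)=\int_{\Delta^k}g_y^{-1}\xi .
\]
For $k=0$ it is the identity. Every face but the last contains $v$, so Stokes'
theorem gives
\begin{equation}\label{stokes}
\de I(\xi)=\sum_{i<k}(-1)^iI(d_i\xi)\qquad\text{if }d_k\xi=0.
\end{equation}
We call $G_y=\{\xi\in S_y:I(\xi)=0\}$ the space of {\sf null variations}.

\begin{Lem}\label{lem-null}
Let $y\in Y_k$ with $k\ge1$.

\textup{(a)} For each $i$ there is a bounded linear map $\zeta\mapsto\xi$ from
$G_{d_iy}$ to $T_yY_k$ such that $d_i\xi=\zeta$ and $d_j\xi=0$ for $j\ne i$.

\textup{(b)} If $\zeta\in S_{d_0y}$ and $a\in A_k(m)$ satisfy $I(\zeta)=\de a$,
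then there is $\xi\in N_y$ with $d_0\xi=\zeta$ and $I(\xi)=a$.
\end{Lem}

\begin{proof}
(a) The isomorphism $g_{d_iy}$ identifies $\zeta$ with a cocycle in
$\Omega_0(\Delta^{k-1})\otimes A$. By Lemma~\ref{lem-forms}(b), $\zeta=D\eta$,
where $\eta$ lies in the same complex and is a bounded linear function of
$\zeta$. Let $\tilde\eta\in C(y)$ be the standard extension of $\eta$, formed in
the trivialization $g_y$, and put $\xi=D\tilde\eta$.

(b) For $i=0$ the vector just constructed has $I(\xi)=0$. Indeed, $\eta$ has
integral zero and $\tilde\eta$ has no $k$-form component. Now choose a
$(k-1)$-form $\beta$ that vanishes on $\Lambda^k_0$ and has integral one over the
remaining face. Then $\xi'=g_y(\dd\beta\otimes a+\beta\otimes\de a)$ lies in
$N_y$ and satisfies $I(\xi')=a$. Moreover $\zeta-d_0\xi'$ is a null variation.
Add to $\xi'$ its extension given by (a).
\end{proof}

\subsection{Reduction to finite dimensions}
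We construct a simplicial manifold $X$ and a simplicial map $f\colon X\to Y$ one
degree at a time, starting from $X_0=M$. Pullbacks of $I$ are again denoted by
$I$.

\subsubsection{Slices}
Suppose $X$ and $f$ are defined below degree $k$. The solutions with boundary in
$X$ form the set
\[
P_k=X(\de\Delta^k)\times_{Y(\de\Delta^k)}Y_k\ \subset\ (X_{k-1})^{k+1}\times Y_k .
\]
It has face maps to $X_{k-1}$, horn maps $\lambda_i$ to $X(\Lambda^k_i)$, and
degeneracies $s_j\colon X_{k-1}\to P_k$. Two of its elements are {\sf homotopic}
if they have the same faces and their images in $Y_k$ are homotopic. We put
$P_0=M$. For $k\ge1$ we shall establish the following properties.
\begin{itemize}
\item[$(1_k)$] $P_k$ is a submanifold, its tangent spaces are given by the
linearized equations, and all $\lambda_i\colon P_k\to X(\Lambda^k_i)$ are
submersions.
\item[$(2_k)$] At each point, $\Psi=(T\lambda_0,I)$ maps $TP_k$ onto
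$TX(\Lambda^k_0)\oplus A_k$, and its kernel is the space $G$ of null variations.
\end{itemize}
Given these, a {\sf slice} is a smooth map $W\to P_k$ from a finite-dimensional
manifold such that the pullback of $\Psi$ is an isomorphism at each point. This
is an open condition, and it is equivalent to $TP_k=TW\oplus G$. We shall also
arrange:
\begin{itemize}
\item[$(3_k)$] $X_k\to P_k$ is a slice that meets every homotopy class.
\end{itemize}
Null variations are killed by all horn maps. So these properties imply that the
horn maps of $X_k$ are submersions, and that
\begin{equation}\label{frame}
I\colon N_x\to A_k\quad\text{is an isomorphism for every }x\in X_k .
\end{equation}
For $k=0$ we have $G=0$, we regard $X_0=P_0$ as a slice, and \eqref{frame} is
trivial.

We shall use the implicit function theorem in the following form. Let $F\to B$ be
a submersion of Banach manifolds, $\varrho\colon F\to P_j$ a smooth map and
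$W\to P_j$ a slice. Suppose that at each point the null variations can be lifted
through $T\varrho$ to vertical vectors by a bounded linear map. Then
\begin{equation}\label{ift}
F\times_{P_j}W\text{ is a submanifold of }F\times W\text{ and submerses to }B.
\end{equation}
Indeed, the vertical vectors and $TW$ together map onto $TP_j$ with a bounded
right inverse.

{}From now on we assume that the three properties hold below degree $k$.

\begin{Lem}\label{lem-P}
Properties $(1_k)$ and $(2_k)$ hold.
\end{Lem}

\begin{proof}
Put $B=X(\Lambda^k_i)$ and $F=B\times_{Y(\Lambda^k_i)}Y_k$. By
Proposition~\ref{prop-Y}, $F\to B$ is a submersion. The $i$th face of a point of
$F$ has its boundary in $X$, which defines $\varrho\colon F\to P_{k-1}$. We have
$P_k=F\times_{P_{k-1}}X_{k-1}$. So $(1_k)$ follows from Lemma~\ref{lem-null}(a)
and \eqref{ift}.

A vector killed by $T\lambda_0$ is a pair $(\zeta,\xi)$. Here $\zeta\in S_x$ is
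tangent to $X_{k-1}$ at the $0$th face, $\xi\in N_y$, and $f_*\zeta=d_0\xi$. If
$I(\xi)=0$, then $I(\zeta)=0$ by \eqref{stokes}, and $\zeta=0$ by \eqref{frame}.
Thus $\ker\Psi=G$.

Finally, given $a\in A_k$, choose $\zeta\in N_x$ with $I(\zeta)=\de a$. If
$k\ge2$, then $I(d_0\zeta)=\de\de a=0$, so $d_0\zeta=0$ by \eqref{frame}. In any
case $\zeta\in S_x$. Lemma~\ref{lem-null}(b) completes $\zeta$ to a pair
$(\zeta,\xi)$ with $I(\xi)=a$.
\end{proof}

A slice does not meet each homotopy class only once, but it meets all nearby
classes.

\begin{Lem}\label{lem-retract}
Let $w$ be a point of a slice $W\to P_k$. On a neighborhood $\calU$ of its image
there is a smooth map $r\colon\calU\to W$, left inverse to the slice near $w$,
together with a homotopy from $q$ to $r(q)$ that depends smoothly on $q\in\calU$.
\end{Lem}

\begin{proof}
Write $y_q$ for the image of $q\in P_k$ in $Y_k$. Let $F$ consist of the pairs
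$(q,u)\in P_k\times Y_{k+1}$ with $\lambda_0u=\lambda_0s_0y_q$. It submerses to
$B=P_k$. Let $\varrho(q,u)\in P_k$ be $d_0u$ together with the faces of $q$. By
Lemma~\ref{lem-null}(a) and \eqref{ift}, $F\times_{P_k}W\to P_k$ is a submersion.
Near $w$ the slice is an embedding, and over its image the constant homotopies
define a section. Extend this section to a neighborhood.
\end{proof}

\subsubsection{Degenerate simplices}
Small slices can be chosen freely. The degeneracy maps, however, must be smooth,
so we need one slice through all degenerate simplices.

\begin{Lem}\label{lem-deg}
There is a slice $W_0\to P_k$ to which the maps $s_j\colon X_{k-1}\to P_k$ lift
smoothly, with $s_is_j=s_{j+1}s_i$ for $i\le j$. It is an open subset of a vector
bundle over $X(\Lambda^k_0)$.
\end{Lem}

\begin{proof}
Put $H=X(\Lambda^k_0)$ and $\lambda=\lambda_0$. For $0\le j<k$ the face $d_{j+1}$
belongs to the horn, so we have smooth maps
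\[
p_j=s_jd_{j+1}\colon H\to P_k,\qquad \pi_j=\lambda p_j\colon H\to H .
\]
The map $\pi_j$ is a retraction onto the closed set $H_j=\lambda s_j(X_{k-1})$.
For $i<j$ the simplicial identities give
$p_j\lambda s_ix=s_is_{j-1}d_jx$. Hence
\begin{equation}\label{moore}
\pi_j(H_i)\subset H_i\quad\text{and}\quad p_j=p_i\pi_j\ \text{ on }H_i
\qquad(i<j).
\end{equation}
In particular the maps $p_j|_{H_j}$ agree on overlaps. They define a section
$\sigma_0$ of $\lambda$ over the closed set $L=\bigcup H_j$.

We claim that $\sigma_0$ extends smoothly near each $z\in L$. Take a chart around
$\sigma_0(z)$ in which $\lambda$ is a projection, and any local section $\sigma$
through that point. For the indices $j$ with $z\in H_j$, in increasing order,
replace $\sigma$ by
\[
\sigma+p_j-\sigma\pi_j ,
\]
where the sum is taken in the fiber coordinate. This imitates Moore's way of
filling horns in a simplicial group. The new section equals $p_j$ on $H_j$. By
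\eqref{moore} it is unchanged on the $H_i$ already treated. The claim follows.

Let $\hat H\to H$ be the pullback of $A_k$ by the last vertex of the horn, and
regard $L$ as a subset of its zero section. Call a smooth map from an open subset
of $\hat H$ to $P_k$ \emph{admissible} if it commutes with the projections to
$H$, equals $\sigma_0$ on $L$, and pulls $I$ back to the identity on the vertical
vectors along $L$.

Admissible maps exist near each point of $L$. In the chart above, add to $\sigma$
a smooth right inverse of $I$ on vertical vectors, which exists by $(2_k)$. In
such a chart, $\chi\phi+(1-\chi)\phi'$ is admissible whenever $\phi$ and $\phi'$
are, for any smooth function $\chi$ on $\hat H$.

Cover $L$ by compact subsets $L_1,L_2,\dots$, each with an admissible map
$\phi_\nu$ defined near it and taking values in one chart. Suppose $\phi$ is
admissible near a compact neighborhood $C_{\nu-1}$ of
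$L_1\cup\dots\cup L_{\nu-1}$. Choose $\chi$ equal to one near $C_{\nu-1}$, with
compact support in the domain of $\phi$. Keep $\phi$ near $C_{\nu-1}$, and use
$\chi\phi+(1-\chi)\phi_\nu$ near $L_\nu$. This is admissible near a compact
neighborhood $C_\nu$ of $C_{\nu-1}\cup L_\nu$.

In the limit we obtain an admissible map near $L$. It satisfies the slice
condition along $L$, hence on an open neighborhood $W_0$. The maps $\lambda s_j$,
followed by the zero section, are the required lifts.
\end{proof}

By $(2_k)$ there is a slice, diffeomorphic to a ball, through each point of
$P_k$. Since $P_k$ is second countable, Lemma~\ref{lem-retract} shows that
countably many of them, $W_1,W_2,\dots$, meet all homotopy classes. We put
\[
X_k=W_0\sqcup W_1\sqcup W_2\sqcup\cdots .
\]
The faces and $f$ are inherited from $P_k$, and the degeneracies take values in
$W_0$. The manifold $X_k$ is Hausdorff and second countable if $X_{k-1}$ is, and
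$(3_k)$ holds. This completes the induction.

\subsubsection{Lie's third theorem}

\begin{Thm}\label{thm-lie3}
Every $NQ$-manifold $\calM$ is integrated by a Lie $\infty$-groupoid $X$ with
$X_0=M$ and with all $X_k$ Hausdorff and second countable. There is a smooth
simplicial map $f\colon X\to Y$ which is a weak equivalence of simplicial sets.

If $\omega$ is a symplectic form of degree $n$ on $\calM$, then $X$ carries an
$n$-shifted symplectic form whose pairings \eqref{pairing} are, up to sign, those
of $\omega$.
\end{Thm}

\begin{proof}
\emph{The Kan condition.} We know that the horn maps of $X$ are submersions.
Given a horn in $X$, fill it in $Y$. By $(3_{k-1})$ the new face is homotopic to
an element of $X_{k-1}$. As $Y$ is Kan, we can change the filler so that this
element is its new face. We obtain a point of $P_k$, and by $(3_k)$ an element of
$X_k$ with the same faces. So $X$ is Kan. The properties $(3_k)$ are the usual
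lifting criterion for a map of Kan complexes to be a weak equivalence.

\emph{The $1$-jet.} Let $\gamma\colon\nabla\to X$ be a point of $\Lie X$ with
values in some supermanifold. For $a\in\calA$ of degree $k$, define
$\Phi(a)(\gamma)$ by
\[
\int_{\Delta^k}f\gamma_k(0,\theta_1,\dots,\theta_k)(a)
=\theta_k\cdots\theta_1\;\Phi(a)(\gamma).
\]
This makes sense because the integral vanishes on degenerate simplices, so it is
divisible by each $\epsilon_j=\theta_j-\theta_{j-1}$. The function $\Phi(a)$ has
degree $k$, and $\Phi$ is the identity on $C^\infty(M)$.

Since $Q$ generates translations, the same integral with arbitrary $\theta_0$
equals $\epsilon_k\cdots\epsilon_1(\Phi(a)+\theta_0Q\Phi(a))$. Apply Stokes'
theorem to $f\gamma_{k+1}(0,\theta_1,\dots,\theta_{k+1})(a)$. Only the $0$th face
contributes to the top monomial, and we get $\Phi(Qa)=Q\Phi(a)$.

Next let $b$ have degree $l$, and expand the $k$-form
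$f\gamma_{k+l}(0,\theta_1,\dots,\theta_{k+l})(a)$ in the monomials $\epsilon_J$,
written in decreasing order. Setting $\epsilon_j=0$ for $j\notin J$ gives a
simplex in the image of $s_J$. So the coefficient of $\epsilon_J$ vanishes for
$|J|<k$. For $|J|=k$ it is $s_J^*\alpha$, where $\alpha$ is a $k$-form on
$\Delta^k$, independent of $J$, with integral $\Phi(a)(\gamma)$. The same holds
for $b$. Multiplying the two expansions and using \eqref{shuffle}, we find
$\Phi(ab)=\Phi(a)\Phi(b)$.

Thus $\Phi$ defines a morphism $\Lie X\to\calM$ over the identity of $M$. By
Theorem~\ref{thm-jet} its linear part in degree $k$ is $\pm I\colon N_k\to A_k$,
which is invertible by \eqref{frame}. So $\Phi$ is an isomorphism.

\emph{The symplectic form.} We transgress $\omega$ as in \cite{AKSZ,CF}.
Substitute the components of a solution for the coordinates in $\omega$, and
their differentials along $Y_k$ for the differentials. The result is a closed
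$2$-form $\ev^*\omega$ on $Y_k$ with values in $\Omega^n(\Delta^k)$, natural in
$k$. Its values are closed forms because $\omega$ is $Q$-invariant. Put
\[
\bomega=f^*\int_{\Delta^n}\ev^*\omega .
\]
This form is closed. We have $s_i^*\bomega=0$ since $\Omega^n(\Delta^{n-1})=0$,
and $\sum(-1)^id_i^*\bomega=0$ by Stokes' theorem on $\Delta^{n+1}$. At a unit,
\eqref{shuffle} shows that \eqref{pairing} equals
$\pm\omega_m(I(\xi),I(\xi'))$, which is perfect by \eqref{frame}.
\end{proof}

\subsection{Monodromy}
In this subsection $\calM$ has degree $n\ge2$. Put
\[
V_m=\ker\bigl(\de\colon A_n(m)\to A_{n-1}(m)\bigr).
\]
The inclusion $V_m[n]\to\calM$ is a morphism, with $Q=0$ on the source. So closed
$V_m$-valued $n$-forms are solutions. Fix an $n$-form on $\Delta^n$ of integral
one. Its product with $a\in V_m$ is a sphere $e(a)\in Y_n$, and $a\mapsto[e(a)]$
is a homomorphism $V_m\to\pi_n(Y,m)$. We call its kernel the {\sf monodromy
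group}:
\[
\Mon_m=\{a\in V_m: e(a)\text{ is homotopic to the unit}\}.
\]
The monodromy is {\sf uniformly discrete} if some neighborhood of the zero
section of $A_n$ contains no nonzero element of any $\Mon_m$. These definitions
are modeled on \cite{CrF} and \cite{H}.

\subsubsection{Truncation}
Let $\tau_nX$ be the quotient of $X$ by homotopy relative to the
$(n-1)$-skeleton of each simplex. It is a Kan complex with unique horn fillers
above degree $n$, and it agrees with $X$ below degree $n$ \cite{H}. We want to
know when it is smooth. Observe that, by \eqref{frame}, the horn maps of $X$ are
local diffeomorphisms above degree $n$.

\begin{Lem}\label{lem-small}
Let $m_0\in M$. There is a homeomorphism $\Exp$ from a neighborhood of $0_{m_0}$
in $\bigcup_mV_m\subset A_n$ onto a neighborhood of the unit $m_0$ in the set of
spheres of $X_n$. It sends zero vectors to units, and $f\Exp(a)$ is homotopic to
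$e(a)$.
\end{Lem}

\begin{proof}
By \eqref{frame}, $I$ is a coframe with values in $A_n(m)$ on the fiber of
$\lambda_0\colon X_n\to X(\Lambda^n_0)$ through the unit $m$. Let $\Exp(ta)$ be
the integral curve of the vector field $I^{-1}a$ that starts at the unit. Near
$0_{m_0}$, $\Exp$ is a diffeomorphism from $A_n$ to the union of these fibers.

By \eqref{stokes}, the curve $c(t)=d_0\Exp(ta)$ has velocity $(I|_N)^{-1}\de a$.
If $\de a=0$ it is constant. Suppose $\de a\ne0$. In a chart, and for $a$ near
$0_{m_0}$, the maps $(I|_N)^{-1}$ along $c$ are all close to one injective linear
map. So $c(1)\ne c(0)$, and $c(1)$ is not a unit. Thus $\Exp(a)$ is a sphere
exactly when $a\in V_m$.

Now apply Lemma~\ref{lem-retract} at the unit $m_0$. For small $a\in V_m$ we get
a smooth path of spheres $z_t=r(e(ta))$, starting at the unit, and a smooth path
of homotopies $u_t$ from $e(ta)$ to $fz_t$. Since $A_{n+1}=0$, equation
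\eqref{stokes} for $\dot u_t$ gives
$I(\dot z_t)=I\bigl(\frac{\dd}{\dd t}e(ta)\bigr)$.

Along $e(ta)$ the matrix $B$ of Lemma~\ref{lem-gauge} has no $1$-form part, as
$n\ge2$. So $g_{e(ta)}$ is the identity on forms of top degree, and
$I(\dot z_t)=a$. Hence $z_t=\Exp(ta)$.
\end{proof}

In the next proofs we use the operator $T=s_{n-1}d_0$ on $n$-simplices. It
replaces the vertices $(0,\dots,n)$ by $(1,\dots,n,n)$, so $T^nx$ is the unit at
the last vertex of $x$. The simplex $s_nx$ has first face $Tx$ and last face $x$.

\begin{Prop}\label{prop-suff}
If the monodromy is uniformly discrete, then $\tau_nX$ is a Lie $n$-groupoid, and
$X\to\tau_nX$ is a local diffeomorphism in each degree.
\end{Prop}

\begin{proof}
Let $\Gamma\subset X_{n+1}$ be the set of homotopies. The maps
$d_1,d_0\colon\Gamma\to X_n$ are pullbacks of the horn maps $\lambda_0$ and
$\lambda_1$, so they are local diffeomorphisms. Thus any two homotopic simplices
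are related by a local diffeomorphism of $X_n$ that preserves homotopy classes.
To make $(\tau_nX)_n$ a manifold, it suffices to show that each $x\in X_n$ has a
neighborhood without distinct homotopic points. Such neighborhoods are then the
charts.

Suppose on the contrary that $x_\nu\ne x'_\nu$ are homotopic and that both
converge to $x$. In the horn $\lambda_0(s_nx_\nu)$ replace the last face by
$x'_\nu$. The resulting horns have fillers $w_\nu$ that converge to $s_nx$. Then
$d_0w_\nu$ and $Tx_\nu$ converge to $Tx$. They are homotopic, because $w_\nu$ and
$s_nx_\nu$ fill the same horn in $\tau_nX$. They are also distinct for large
$\nu$. Otherwise $w_\nu$ and $s_nx_\nu$ would have the same image under the local
diffeomorphism $\lambda_{n+1}$, which would give $x_\nu=x'_\nu$.

After $n$ repetitions, one of the two sequences consists of units. The other
consists of spheres that are homotopic to units, are not units, and converge to a
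unit. By Lemma~\ref{lem-small} they are $\Exp(a_\nu)$, with nonzero monodromy
elements $a_\nu$ tending to a zero vector. This contradicts uniform discreteness.

So $(\tau_nX)_n$ is a manifold, and its horn maps are surjective submersions
because those of $X_n$ are. For $k>n$ we give $(\tau_nX)_k$, inductively, the
smooth structure of its space of horns. The projection from $X_k$ is then a
surjective local diffeomorphism, since it is a local diffeomorphism on horns. It
follows that the structure maps are smooth and that the horn maps are bijective
local diffeomorphisms.
\end{proof}

\subsubsection{Holonomy}
For the converse we must compare $Y$ with an arbitrary integration $Z$, which
need not map to $Y$. Let $Z^\delta$ be the underlying simplicial set of $Z$. For
an abelian group $V$, let $K(V,n)$ be the simplicial group of normalized
$V$-valued $n$-cocycles on the standard simplices. If $V$ is a vector space, then
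$\Lie K(V,n)=V[n]$.

\begin{Lem}\label{lem-hol}
Let $Z$ be a Lie $\infty$-groupoid, and let $B$ be a simplex or its boundary. A
solution $y$ on $B$ with values in $\Lie Z$ determines a homotopy class
\[
\hol(y)\colon B\to|Z^\delta|,
\]
natural in $Z$ and compatible with restriction to the boundary. For $Z=K(V,n)$ it
is, up to sign, the de Rham class of $y$ in $H^n(B;V)$.
\end{Lem}

\begin{proof}
For a finite simplicial complex $K$ with ordered vertices put
$Z^K_j=Z(K\star\Delta^j)$, where $\star$ is the join. Thus $Z^\emptyset=Z$. We
have
\[
\de\Delta^k\star\Delta^0=\Lambda^{k+1}_{k+1},\qquad
(\de\Delta^k\star\Delta^j)\cup(\Delta^k\star\Lambda^j_i)=\Lambda^{k+1+j}_{k+1+i}.
\]
So $Z^{\Delta^k}\to Z^{\de\Delta^k}$ is a surjective submersion in degree zero,
and so are all its relative horn maps. By induction on cells, each $Z^K$ is a Lie
$\infty$-groupoid. By Theorem~\ref{thm-jet},
\begin{equation}\label{subm}
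\Lie Z^{\Delta^k}\to\Lie Z^{\de\Delta^k}
\end{equation}
is a surjective submersion of $NQ$-manifolds. Their bases may be non-Hausdorff,
which is harmless since we only use them locally.

Solutions lift locally along such a submersion. Indeed, take coordinates in which
it is a projection, and use the map $\kappa$ centered at a given point of $B$.
Complete the closed form $\kappa(y)$ by constants to a closed form $c$ upstairs.
For small $t$, the form $\ell_t^*c$ is close to a constant field, so it is the
image under $\kappa$ of a solution. Rescaling gives the local lift.

Let $\calP_k$ be the sheaf on $B$ of solutions in $\Lie Z^{\Delta^k}$ that lift
$y$. The functor $K\mapsto\Lie Z^K=\Hom(K\star\nabla,Z)$ turns the attachment of
cells into fiber products along \eqref{subm}. So $\calP(\de\Delta^k)$ is the
sheaf of lifts to $\Lie Z^{\de\Delta^k}$. By local lifting, the stalks of the
simplicial sheaf $\calP$ are contractible Kan complexes.

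Restriction to $\Delta^k$ gives a morphism from $\Lie Z^{\Delta^k}$ to the
ordinary manifold $Z_k$, on which $Q=0$. Solutions with values in $Z_k$ are
locally constant. We thus have maps of simplicial sheaves
\[
*\longleftarrow\calP\longrightarrow Z^\delta,
\]
of which the first is a stalkwise equivalence. By Verdier's hypercovering theorem
\cite{J}, there is an open hypercover $U_\bullet$ of $B$ with a map to $\calP$,
unique up to refinement and homotopy. The realization of $U_\bullet$ is weakly
equivalent to $B$ \cite{DI}, and it maps to $|Z^\delta|$. This defines
$\hol(y)$, with the stated naturality.

For $Z=K(V,n)$, a $j$-simplex of $Z^{\Delta^k}$ is a cocycle on the join. It
consists of an $n$-cocycle $z$ on $\Delta^k$ and of cochains $c_J$ of degree
$n-|J|$ on $\Delta^j$, indexed by sets $J$ of at most $n$ vertices of $\Delta^k$.
The normalized cochains of $\nabla$ form the de Rham complex of $\bbR^{0|1}$. So
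a section of $\calP_k$ is given by the same data, with forms in place of the
cochains $c_J$. The equations are
\[
c_\emptyset=y,\qquad \dd c_J=\pm(\check\delta c)_J,\qquad
(\check\delta c)_J=\pm z_J\quad\text{for }|J|=n+1,
\]
where $\check\delta$ is the \v Cech differential. This is the \v Cech--de Rham
zigzag from the closed form $y$ to the cocycle $z$.
\end{proof}

\begin{Prop}\label{prop-nec}
If a Lie $n$-groupoid $Z$ integrates $\calM$, then the monodromy is uniformly
discrete.
\end{Prop}

\begin{proof}
Homotopic $n$-simplices of $Z$ are equal. So the spheres in $Z_n$ at $m$ form the
abelian group $\Pi_m=\pi_n(Z^\delta,m)$. We first show that it is a Lie group
with Lie algebra $V_m$.

For $x\in Z_n$, consider the tangent vectors at $s_nx$ that are killed by
$d_1,\dots,d_n$ and by $d_0d_{n+1}$. Since $\lambda_0$ and $\lambda_{n+1}$ are
diffeomorphisms, $d_{n+1}$ identifies this space with $S_x$, and $d_0$ identifies
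it with $S_{Tx}$. Hence $\dim S_x=\dim S_{T^nx}=\dim V_m$, where $m$ is the last
vertex of $x$. So $d_0$ has constant rank on the fiber of $\lambda_0$ through the
unit $m$. Therefore $\Pi_m$ is a submanifold, with tangent space $V_m$ at the
unit. The group operations are given by filling horns, so they are smooth.

The simplices of $Z$ whose $(n-1)$-skeleton is the unit $m$ form a copy of
$K(\Pi_m,n)$. Its inclusion is smooth, again by the uniqueness of fillers. The
exponential map of $\Pi_m$ thus gives a morphism $K(V_m,n)\to Z$, whose $1$-jet
is the inclusion $V_m[n]\to\calM$.

Let $a\in\Mon_m$. Then some solution on $\Delta^{n+1}$ is $e(a)$ on one face and
constant on the others. Its boundary value is a closed $V_m$-valued form with
integral $\pm a$. By Lemma~\ref{lem-hol}, the holonomy of this boundary value is
null-homotopic, and it represents $\exp(\pm a)\in\Pi_m$. So $\exp a=1$.

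It remains to bound such $a$ from below, uniformly for $m$ near a given $m_0$.
Take coordinates $(m,u)$ on $Z_n$ in which $m$ is the last vertex and the units
are given by $u=0$. The product in $\Pi_m$ is the restriction of a smooth map on
the submanifold $Z(\Lambda^{n+1}_1)\subset(Z_n)^{n+1}$. So it is the restriction
of a smooth function $\mu(m,u,u')$. Replace $\mu$ by
\[
\mu(m,u,u')-\mu(m,u,0)-\mu(m,0,u')+\mu(m,0,0)+u+u'.
\]
This does not change its values on $\Pi_m\times\Pi_m$, and it achieves
$\de_{u'}\mu(m,u,0)=1+O(|u|)$. The one-parameter subgroup $u(t)=\exp(ta)$
satisfies $\dot u=\de_{u'}\mu(m,u,0)\,a$. Hence $u(1)=a+O(|a|^2)$, uniformly in
$m$, and $\exp a\ne1$ for small $a\ne0$.
\end{proof}

\subsubsection{The integrability criterion}

\begin{Thm}\label{thm-crit}
For an $NQ$-manifold $\calM$ of degree $n\ge2$ the following are equivalent:
\begin{enumerate}
\item $\calM$ is integrated by a Lie $n$-groupoid;
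\item the monodromy of $\calM$ is uniformly discrete;
\item $\tau_nX$ is a Lie $n$-groupoid and $X\to\tau_nX$ is a local diffeomorphism
in each degree.
\end{enumerate}
If they hold and $\calM$ has a symplectic form of degree $n$, then $\tau_nX$ is a
symplectic Lie $n$-groupoid integrating $\calM$.
\end{Thm}

\begin{proof}
Propositions~\ref{prop-nec} and~\ref{prop-suff} give (1)$\Rightarrow$(2) and
(2)$\Rightarrow$(3). Under (3) the projection induces an isomorphism of $1$-jets,
which gives (1).

Now restrict the identity $\sum(-1)^id_i^*\bomega=0$ to the manifold $\Gamma$ of
homotopies. There the faces $d_i$ with $i\ge2$ factor through $s_0$, so
$d_0^*\bomega=d_1^*\bomega$. Thus $\bomega$ descends to $(\tau_nX)_n$. Its
properties descend as well, since the projections are surjective local
diffeomorphisms.
\end{proof}

\begin{Cor}\label{cor-up}
Every $NQ$-manifold of degree $n\ge1$ is integrated by a Lie $(n+1)$-groupoid. In
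the symplectic case this groupoid can be chosen $n$-shifted symplectic.
\end{Cor}

\begin{proof}
Regard $\calM$ as having degree $n+1$. Since $A_{n+1}=0$, the monodromy vanishes
and $\tau_{n+1}X$ is smooth. It has the same $n$-simplices as $X$, so it carries
$\bomega$.
\end{proof}

\subsubsection{Remarks}
\begin{Rem}[choices]
By Lemma~\ref{lem-retract}, the lifting property $(3_k)$ holds for germs of
smooth families. So $f$ is also a stalkwise weak equivalence of simplicial
sheaves on manifolds. The higher stack presented by $X$ is therefore that of $Y$.
It is independent of the slices and functorial in $\calM$.
\end{Rem}

\begin{Rem}[no lines]\label{rem-lines}
The manifold $\Gamma$ is second countable and $d_1\colon\Gamma\to X_n$ is a local
diffeomorphism. So homotopy classes in $X_n$ are countable. By
Lemma~\ref{lem-small}, a monodromy group never contains a line.
\end{Rem}

\begin{Rem}[known cases]
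For $n=1$, Corollary~\ref{cor-up} is the theorem of \cite{TZ} in simplicial form,
and the counterpart of Theorem~\ref{thm-crit} is the theorem of \cite{CrF}. When
$M$ is a point, the existence statement in Theorem~\ref{thm-lie3} is that of
\cite{RW}, and the discreteness condition appears in \cite{H}.
\end{Rem}

\section{The Courant sigma model}\label{s-3}
We now take $n=2$. The AKSZ construction then gives a three-dimensional theory,
the Courant sigma model \cite{R2}.

\subsection{The target and its integration}
A Courant algebroid is a vector bundle $E\to M$ with a nondegenerate symmetric
pairing, an anchor $\rho\colon E\to TM$ and a bracket, subject to the axioms of
\cite{LWX}. By \cite{R1,S1} it is the same thing as an $NQ$-manifold with a
symplectic form of degree two. The tangent complex is
\[
T^*M\xrightarrow{\ \rho^*\ }E\xrightarrow{\ \rho\ }TM .
\]
So $V_m=\ker\rho^*_m$ is the conormal space of the leaf through $m$, and
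$\Mon_m$ is a subgroup of it. Theorem~\ref{thm-crit} and Corollary~\ref{cor-up}
give the following answer to the question of \cite{LWX}.

\begin{Thm}\label{thm-courant}
Every Courant algebroid is integrated by a $2$-shifted symplectic Lie
$3$-groupoid. Moreover, the following are equivalent:
\begin{enumerate}
\item it is integrated by a Lie $2$-groupoid;
\item it is integrated by a symplectic Lie $2$-groupoid;
\item the groups $\Mon_m\subset\ker\rho_m^*$ are uniformly discrete in $T^*M$.
\end{enumerate}
\end{Thm}

The manifolds of $0$-, $1$- and $2$-simplices are $M$, a manifold of dimension
$\dim M+\operatorname{rk}E$, and a manifold of twice that dimension. If $\rho$ is
onto, then $\rho^*$ is injective, and we obtain:

\begin{Cor}
Every transitive Courant algebroid is integrated by a finite-dimensional
symplectic Lie $2$-groupoid.
\end{Cor}

\subsection{Examples}
\begin{Exa}
Let $A$ be any Lie algebroid, integrable or not, and let $E=A\oplus A^*$ with the
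zero bracket on $A^*$. Then $\calM=T^*[2]A[1]$. Scaling the cotangent fibers
preserves $Q$ and rescales $V_m$. So $\Mon_m$ is invariant under nonzero scalars,
and it vanishes by Remark~\ref{rem-lines}. Hence $E$ is integrated by a
symplectic Lie $2$-groupoid.
\end{Exa}

Next let $L$ be a manifold and $H_t$, $t\in\bbR^q$, a smooth family of closed
$3$-forms on $L$. Over $M=L\times\bbR^q$ consider $E=TL\oplus T^*L$, with the
Courant bracket along $L$ twisted by $H_t$.

\begin{Prop}
The monodromy group of $E$ at $(x,t)$ consists of the differentials with respect
to $t$ of the periods $\int_\sigma H_t$, for $\sigma\in\pi_3(L,x)$.
\end{Prop}

\begin{proof}
We have $\calM=T^*[2](T[1]L\times\bbR^q)$. Take coordinates $x^i,\xi^i,t^j$, with
conjugate momenta $p_i,\eta_i,b_j$. The Hamiltonian of $Q$ is
$\xi^ip_i+H_t(\xi)$. Up to signs,
\[
Qx^i=\xi^i,\qquad Qt^j=0,\qquad Q\eta_i=p_i+\frac{\de H_t}{\de\xi^i},\qquad
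Qb_j=\frac{\de H_t}{\de t^j}.
\]
The equations for $x$ and $\eta$ determine $\xi$ and $p$, and the equations for
$\xi$ and $p$ then follow from $Q^2=0$. So a solution consists of a map $\sigma$
to $L$, a constant $t$, an arbitrary $1$-form $\eta$ with values in
$\sigma^*T^*L$, and $2$-forms $b_j$ with $\dd b_j=\sigma^*\de H_t/\de t^j$.

A covector $a=a_j\dd t^j$ belongs to the monodromy group if and only if some
solution on $\Delta^3$ is $e(a)$ on the $0$th face and constant on the others. In
that case $\sigma$ is constant on the boundary, and
$a_j=\int_\sigma\de H_t/\de t^j$ by Stokes' theorem.

Conversely, let $\sigma$ be a smooth map, constant on the boundary, for which
this equality holds. Take $\eta=0$. By Lemma~\ref{lem-forms}(b) the equation for
$b_j$ can be solved with the required boundary values.
\end{proof}

\begin{Exa}
Let $L=S^3$, $q=1$ and $H_t=\varphi(t)\,\mathrm{vol}$, where the total volume is
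one. Then $\Mon_{(x,t)}=\bbZ\,\varphi'(t)\,\dd t$.

For $\varphi(t)=t$ the Courant algebroid is integrated by a symplectic Lie
$2$-groupoid. For $\varphi(t)=t^2$ every monodromy group is discrete, but their
nonzero elements accumulate at the zero section as $t\to0$. So this Courant
algebroid over $S^3\times\bbR$ is integrated by no Lie $2$-groupoid, although its
restriction to every leaf is exact. In particular, the degree $n+1$ in
Corollary~\ref{cor-up} cannot be lowered in general.
\end{Exa}

\begin{thebibliography}{99}

\bibitem{AM} Y. Ait Mohamed and M. Mayrand, \emph{Integration and quantization of
1-shifted coisotropics}, arXiv:2610.10151.

\bibitem{AKSZ} M. Alexandrov, M. Kontsevich, A. Schwarz and O. Zaboronsky,
\emph{The geometry of the master equation and topological quantum field theory},
Int. J. Mod. Phys. A \textbf{12} (1997), 1405--1429.

\bibitem{Ca} H. Cartan, \emph{Sur les r\'etractions d'une vari\'et\'e}, C. R.
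Acad. Sci. Paris S\'er. I \textbf{303} (1986), 715.

\bibitem{CF} A. S. Cattaneo and G. Felder, \emph{On the AKSZ formulation of the
Poisson sigma model}, Lett. Math. Phys. \textbf{56} (2001), 163--179.

\bibitem{CF2} A. S. Cattaneo and G. Felder, \emph{Poisson sigma models and
symplectic groupoids}, Progr. Math. \textbf{198} (2001), 61--93.

\bibitem{CF3} A. S. Cattaneo and G. Felder, \emph{Coisotropic submanifolds in
Poisson geometry and branes in the Poisson sigma model}, Lett. Math. Phys.
\textbf{69} (2004), 157--175.

\bibitem{CrF} M. Crainic and R. L. Fernandes, \emph{Integrability of Lie
brackets}, Ann. of Math. \textbf{157} (2003), 575--620.

\bibitem{CZ} M. Cueca and C. Zhu, \emph{Shifted symplectic higher Lie groupoids
and classifying spaces}, Adv. Math. \textbf{413} (2023).

\bibitem{DI} D. Dugger and D. C. Isaksen, \emph{Topological hypercovers and
$\mathbb A^1$-realizations}, Math. Z. \textbf{246} (2004), 667--689.

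\bibitem{G} E. Getzler, \emph{Lie theory for nilpotent $L_\infty$-algebras},
Ann. of Math. \textbf{170} (2009), 271--301.

\bibitem{H} A. Henriques, \emph{Integrating $L_\infty$-algebras}, Compos. Math.
\textbf{144} (2008), 1017--1045.

\bibitem{J} J. F. Jardine, \emph{Local Homotopy Theory}, Springer, 2015.

\bibitem{LRWZ} D. Li, L. Ryvkin, A. Wessel and C. Zhu, \emph{Differentiating
$L_\infty$ groupoids}, arXiv:2309.00901.

\bibitem{LBS} D. Li-Bland and P. \v Severa, \emph{Integration of exact Courant
algebroids}, Electron. Res. Announc. Math. Sci. \textbf{19} (2012), 58--76.

\bibitem{LWX} Z.-J. Liu, A. Weinstein and P. Xu, \emph{Manin triples for Lie
bialgebroids}, J. Differential Geom. \textbf{45} (1997), 547--574.

\bibitem{MT} R. A. Mehta and X. Tang, \emph{From double Lie groupoids to local
Lie 2-groupoids}, Bull. Braz. Math. Soc. \textbf{42} (2011), 651--681.

\bibitem{MT2} R. A. Mehta and X. Tang, \emph{Symplectic structures on the
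integration of exact Courant algebroids}, J. Geom. Phys. \textbf{127} (2018),
68--83.

\bibitem{N} J. Nuiten, \emph{Lie algebroids in derived differential topology},
Ph.D. thesis, Utrecht University, 2018.

\bibitem{RW} C. L. Rogers and J. Wolfson, \emph{Lie's third theorem for Lie
$\infty$-algebras}, arXiv:2409.08957.

\bibitem{R1} D. Roytenberg, \emph{On the structure of graded symplectic
supermanifolds and Courant algebroids}, Contemp. Math. \textbf{315} (2002),
169--185.

\bibitem{R2} D. Roytenberg, \emph{AKSZ--BV formalism and Courant
algebroid-induced topological field theories}, Lett. Math. Phys. \textbf{79}
(2007), 143--159.

\bibitem{S1} P. \v Severa, \emph{Some title containing the words ``homotopy'' and
``symplectic'', e.g. this one}, Travaux Math. \textbf{16} (2005), 121--137.

\bibitem{S2} P. \v Severa, \emph{$L_\infty$ algebras as 1-jets of simplicial
manifolds (and a bit beyond)}, arXiv:math/0612349.

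\bibitem{SS} P. \v Severa and M. \v Sira\v n, \emph{Integration of differential
graded manifolds}, Int. Math. Res. Not. (2020), 6769--6814.

\bibitem{SZ} Y. Sheng and C. Zhu, \emph{Higher extensions of Lie algebroids},
Commun. Contemp. Math. \textbf{19} (2017).

\bibitem{Su} D. Sullivan, \emph{Infinitesimal computations in topology}, Publ.
Math. IH\'ES \textbf{47} (1977), 269--331.

\bibitem{TZ} H.-H. Tseng and C. Zhu, \emph{Integrating Lie algebroids via
stacks}, Compos. Math. \textbf{142} (2006), 251--270.

\end{thebibliography}

\end{document}
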